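\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\bP}{\mathbf P}
\newcommand{\bE}{\mathbf E}
\newcommand{\1}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm d}
\newcommand{\D}{\mathcal D}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{On temperature chaos for directed polymers and elastic manifolds in a Gaussian environment}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a $D$-dimensional elastic manifold with values in $\R^d$ in a short-range Gaussian environment, the case $D=1$ being the directed polymer. It has long been predicted that an arbitrarily small change of temperature moves such a system to a different part of the environment. We prove that for $D\le4$, every $d$ and any two distinct positive temperatures, the overlap between the two Gibbs measures vanishes in the large volume limit. For $D\ge5$ it does not.
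\end{abstract}

\maketitle

\section{Introduction}

This note is about two copies of a directed polymer, or more generally of an elastic manifold, that share a random environment but are kept at different temperatures. At low temperature the environment localizes the polymer, and two samples taken at the \emph{same} temperature spend most of their time together; see~\cite{Comets} for background. Fisher and Huse~\cite{FH} predicted that this breaks down for samples taken at \emph{different} temperatures, however close, once the polymer is long enough. The phenomenon is called temperature chaos. It is supported by simulations and renormalization arguments~\cite{SY,LD}, but the only rigorous result for polymers that we know of, \cite{GGH}, needs one temperature to be much lower than the other. Our purpose is to prove temperature chaos for \emph{every} pair of distinct positive temperatures, in every transversal dimension, for the model with Gaussian elasticity and Gaussian environment.

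Let $D,d\ge1$ and $\Lambda=\{1,\dots,L\}^D$. Let $G$ be the inverse of $-\Delta$ on $\Lambda$, where $\Delta u(s)=\sum_{|e|=1}(u(s+e)-u(s))$ and $u=0$ outside $\Lambda$. For $D=1$ we also admit $G(s,t)=s\wedge t$. Given $\kappa>0$, let $(X=(X_s)_{s\in\Lambda},P^\kappa)$ be the centered Gaussian field in $\R^d$ whose $d$ components are independent with covariance $\kappa G$. For $D=1$, this is a Gaussian bridge or a Gaussian random walk.

Let $(\xi=(\xi_s)_{s\in\Lambda},\P)$ be independent white noises on $\R^d$, viewed as random tempered distributions. For a function $h$ on $\R^d$, put $h_x=h(\cdot-x)$. We fix a real, even Schwartz function $\phi$ such that
\begin{equation}\label{eq:phi}
\|\phi\|_2=1\quad\text{and}\quad\widehat\phi\ne0\text{ almost everywhere.}
\end{equation}
The second condition is automatic if $\phi$ is a Gaussian or has compact support. The potential $\omega_s(x)=\xi_s(\phi_x)$ is a smooth stationary Gaussian field with covariance $\phi*\phi$. For $\beta>0$, the Hamiltonian, the Gibbs measure and the free energy are
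\begin{equation*}
H(\xi,X)=\sum_{s\in\Lambda}\omega_s(X_s),\qquad
\mu^{\kappa,\beta}_\xi(\dd X)=\frac{e^{\beta H(\xi,X)}}{Z^{\kappa,\beta}}P^\kappa(\dd X),\qquad
F^{\kappa,\beta}=\frac1\beta\log Z^{\kappa,\beta},
\end{equation*}
where $Z^{\kappa,\beta}=E^\kappa[e^{\beta H(\xi,X)}]$. We drop indices that are clear from the context, and write $\mu[U]$ for the integral of $U$ under $\mu$.

Now take two pairs of parameters $(\kappa_i,\beta_i)$, $i=1,2$, with Gibbs measures $\mu_i$ and free energies $F_i$ built from the same $\xi$. Their \emph{overlap} at range $r>0$ is
\begin{equation*}
q_L(r)=\frac1{|\Lambda|}\sum_{s\in\Lambda}\E\big[\mu_1\otimes\mu_2\big(|X^1_s-X^2_s|\le r\big)\big].
\end{equation*}

\begin{remark}
There are two conventions for changing the temperature. In the probability literature the reference measure stays fixed, so that $\kappa_1=\kappa_2$. In physics the inverse temperature also multiplies the elastic energy, so that $\kappa_i=1/\beta_i$. We leave $\kappa_1$ and $\kappa_2$ arbitrary in order to cover both.
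\end{remark}

We first record two standard properties of the model. The first is the localization mentioned above, and the second is an input to our proof.

\begin{thmx}\label{thm:known}
\begin{enumerate}
\item[(i)] If $\beta_1=\beta_2=\beta\ge2$ and $\kappa_1=\kappa_2\le1$, then $q_L(r)\ge1-C\beta^{-1}\log\beta$, where $C$ depends only on $r,\phi,d$ and $D$.
\item[(ii)] For any $\kappa,\beta>0$, let $a_s=\|\phi\|_\infty^{-1}\sup_y\E\,\mu[|\phi(y-X_s)|]\in(0,1]$. Then
\begin{equation*}
\Var F\le\|\phi\|_1\|\phi\|_\infty\sum_{s\in\Lambda}\int_0^1a_s^{t/2}\,\dd t.
\end{equation*}
\end{enumerate}
\end{thmx}

Statements of type (i) can be found in~\cite{CC,BC}, and (ii) is a form of Talagrand's inequality~\cite{Tal}, as used in~\cite{BKS,Cha}. These references treat other models, so the appendix contains the short proofs. Our main result shows that the behavior in (i) disappears as soon as the temperatures differ, exactly when $D\le4$.

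\begin{theorem}\label{thm:main}
Let $d\ge1$, $\kappa_1,\kappa_2>0$ and $\beta_1,\beta_2>0$ with $\beta_1\ne\beta_2$.
\begin{enumerate}
\item[(i)] If $D\le4$, in particular for the directed polymer, then $\lim_{L\to\infty}q_L(r)=0$ for every $r>0$.
\item[(ii)] If $D\ge5$, then there is $C<\infty$ such that $q_L(r)\ge1-Cr^{-2}$ for all $L$ and $r$.
\end{enumerate}
\end{theorem}

The closest earlier work is by Ganguly, Ginsburg and Himwich~\cite{GGH}. For the continuum directed random polymer in dimension $1+1$, they show that the two free energies decouple in a regime where $\beta_1\ll\beta_2$. Their argument rests on the fact that the two polymers then fluctuate on different scales. Their model and their notion of chaos differ from ours, so Theorem~\ref{thm:main} does not contain their result. The new point is that the temperatures are fixed and may be arbitrarily close, as in the prediction of~\cite{FH}, and that neither planarity nor exact solvability is used. Chaos under a perturbation of the \emph{environment} is better understood~\cite{Cha,GH}. The methods used there depend on the fresh randomness that such a perturbation introduces, and a change of temperature introduces none.

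We take one observation from the method of Fukushima and Junk~\cite{FJ}, which builds on~\cite{Junk} and was used to identify large deviation rate functions. It combines the observation that the environment seen from a fixed path has the original law with a Cram\'er transform of the reference walk and a convexity inequality. We use the same invariance, but look at the environment from a sample of the Gibbs measure. This bounds the fluctuations of additive observables along the sample at any temperature. An identity for a Jacobian determinant of the pair $(F_1,F_2)$ then turns that bound into chaos.

\begin{remark}
Temperature chaos was first discussed for spin glasses; see~\cite{BM}. Among mean-field models, it has been proved for some mixed $p$-spin models~\cite{Pan,BSZ} and disproved for pure spherical models at low temperature~\cite{Sub}. Gaussian integration by parts was applied to the problem, in a different way, in~\cite{CP}.
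\end{remark}

The threshold in Theorem~\ref{thm:main} is the one at which the manifold stops being rough. For ground states, this threshold was established by Dembin, Elboim, Hadas and Peled~\cite{DEHP}, who also exploit the invariance of the environment under shifts. We derive the version needed at positive temperature in Lemmas~\ref{lem:width} and~\ref{lem:var}.

\section{Proof of the main result}

For $x\in(\R^d)^\Lambda$, define the environment seen from $x$ by $\xi^x_s(h)=\xi_s(h_{x_s})$. The observation that we take from~\cite{FJ,Junk} is that, for every fixed $x$,
\begin{equation}\label{eq:shift}
\xi^x\text{ has law }\P\qquad\text{and}\qquad H(\xi^x,y)=H(\xi,x+y).
\end{equation}
The convexity inequalities that accompany it here are the following.

\begin{thmx}\label{thm:convex}
\begin{enumerate}
\item[(i)] \textup{(\cite{Pre})} The marginals of an integrable log-concave function on $\R^n$ are log-concave.
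\item[(ii)] \textup{(\cite[Theorem 4.1]{BL})} If a probability measure $\nu$ on $\R^n$ has a log-concave density with respect to the standard Gaussian measure, then $\Var_\nu U\le\nu[|\nabla U|^2]$ for every polynomial $U$.
\item[(iii)] \textup{(\cite[Lemma 5.5]{LV})} A log-concave probability density on $\R$ with variance $\sigma^2$ is bounded by $1/\sigma$.
\end{enumerate}
\end{thmx}

Here is the plan. If the two systems overlap, then the gradients of $F_1$ and $F_2$ with respect to the environment are large in the same places. They are not proportional there, because $\beta_1\ne\beta_2$, and a suitable weighted sum of Jacobian determinants therefore has a mean of order $|\Lambda|$. On the other hand, a Jacobian is a divergence. Integration by parts identifies this mean with the covariance of $F_2$ and an additive observable along the first system. Their standard deviations are $o(|\Lambda|^{1/2})$ and $O(|\Lambda|^{1/2})$, which is a contradiction.

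Constants in this section may depend on all parameters except $L$. We write $\D$ for the Malliavin derivative, that is, the gradient with respect to the white noise in $L^2(\Lambda\times\R^d)$. For fixed $L$, both $Z$ and $Z^{-1}$ have all moments by Jensen's inequality, and each directional derivative of $F$ of order at least one is bounded. This justifies the differentiations and integrations by parts below.

The first three lemmas concern a single pair $(\kappa,\beta)$. Let
\begin{equation*}
\bP(\dd\xi,\dd X)=\P(\dd\xi)\,\mu_\xi(\dd X),\qquad\eta=\xi^X .
\end{equation*}
The law of $\eta$ is no longer $\P$, but it can be compared with $\P$:

\begin{lemma}\label{lem:frame}
Under $\bP$, the following statements hold.
\begin{enumerate}
\item[(i)] The law of $X$ is symmetric and has a log-concave density.
\item[(ii)] If $U$ belongs to the first or the second Wiener chaos, then $\Var_{\bP}U(\eta)\le\bE\|\D U(\eta)\|^2$.
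\item[(iii)] For every $s$ and every Schwartz function $h$, we have $\bE[\eta_s(h)^2]\le(1+4\beta^2)\|h\|_2^2$. If $h$ is odd, then $\bE[\eta_s(h)]=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p$ be the density of $P^\kappa$ and $A=(\kappa G)^{-1}$. By~\eqref{eq:shift}, we have $Z=\int e^{\beta H(\xi^x,y)}p(x+y)\,\dd y$ for every $x$, and the density of $(\eta,X)$ with respect to $\P\otimes\dd x$ is
\begin{equation}\label{eq:Psi}
\Psi(\eta,x)=\frac{p(x)e^{\beta H(\eta,0)}}{\int e^{\beta H(\eta,y)}p(x+y)\,\dd y}
=\Big(\int e^{\beta H(\eta,y)-\beta H(\eta,0)-\langle x,Ay\rangle-\frac12\langle y,Ay\rangle}\,\dd y\Big)^{-1}.
\end{equation}
Thus $x$ enters only through a Cram\'er transform of the reference measure, and the exponent is affine in the pair $(\eta,x)$.

To work in finite dimension, let $\zeta_1,\zeta_2,\dots$ be the coordinates of $\eta$ in an orthonormal basis of $L^2(\Lambda\times\R^d)$. Let $H_n(\eta,y)$ be the part of $H(\eta,y)$ spanned by $\zeta_1,\dots,\zeta_n$, and define $\Psi_n$ by~\eqref{eq:Psi} with $H_n$ in place of $H$. By H\"older's inequality, $\Psi_n$ is log-concave in $(\zeta_1,\dots,\zeta_n,x)$. For fixed $x$, the numerator and the denominator of $\Psi_n$ converge in $L^2(\P)$ to those of $\Psi$. Jensen's inequality gives
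\begin{equation*}
\frac{\Psi_n(\eta,x)}{p(x)}\le\int e^{\beta H_n(\eta,0)-\beta H_n(\eta,y)}p(x+y)\,\dd y.
\end{equation*}
Under $\P$, the variable $H_n(\eta,y)$ is centered Gaussian with variance at most $|\Lambda|$, so every moment of the right-hand side is bounded uniformly in $n$ and $x$. Consequently,
\begin{equation}\label{eq:conv}
\Psi_n/p\to\Psi/p\quad\text{in }L^q(\P\otimes P^\kappa)\text{ for all }q<\infty.
\end{equation}

By Theorem~\ref{thm:convex}~(i), the functions $\int\Psi_n\,\dd\P$ and $\int\Psi_n\,\dd x$ are log-concave. The former converges in $L^1$ to the density of $X$, which is therefore log-concave. We apply Theorem~\ref{thm:convex}~(ii) to the latter, after normalization, and let $n\to\infty$ using~\eqref{eq:conv}. This proves (ii) for polynomials in finitely many $\zeta_j$. An element of a fixed chaos is the limit of such polynomials in every $L^q(\P)$, together with its gradient. Since $\Psi/p\in L^2$, (ii) follows.

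By~\eqref{eq:Psi} and $\|\phi\|_2=1$, the derivative of $\log\Psi$ with respect to $\eta_s$ in the direction $h$ is at most $2\beta\|h\|_2$ in absolute value. Gaussian integration by parts yields $|\bE[\eta_s(h)]|\le2\beta\|h\|_2$, and with (ii) we obtain the bound in (iii). Finally, since $\phi$ is even, $\bP$ is invariant under the simultaneous reflection of $\xi$ and $X$ through the origin of $\R^d$. This gives the symmetry in (i) and the last claim of (iii).
\end{proof}

Next we estimate the width $w_s^2=\bE[|X_s|^2]$. Let $\bar\mu_t$ be the law of $X_t$ under $\bP$. The identity~\eqref{eq:tilt} below is known in physics as the statistical tilt symmetry~\cite{SVBO}, and the projection onto the first chaos follows the idea of~\cite{WA}.

\begin{lemma}\label{lem:width}
For every $s\in\Lambda$,
\begin{equation*}
\beta^2\kappa^2\sum_tG(s,t)^2\,\|\nabla\phi*\bar\mu_t\|_2^2\ \le\ w_s^2-d\kappa G(s,s)\ \le\ \beta^2\kappa^2\|\nabla\phi\|_2^2\sum_tG(s,t)^2.
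\end{equation*}
\end{lemma}

\begin{proof}
Let $\lambda\in\R^d$. The Cram\'er transform of $P^\kappa$ by $e^{\langle\lambda,X_s\rangle}$ is the law of $X+v$, where $v_t=\kappa G(s,t)\lambda$. Hence, for a smooth function $u$ with bounded gradient,
\begin{equation*}
\frac{\mu_\xi[u(X_t)e^{\langle\lambda,X_s\rangle}]}{\mu_\xi[e^{\langle\lambda,X_s\rangle}]}=\mu_{\xi^v}[u(X_t+v_t)].
\end{equation*}
We take expectations, use~\eqref{eq:shift} and differentiate at $\lambda=0$ to get
\begin{equation}\label{eq:tilt}
\E\big[\Cov_\mu(X_s,u(X_t))\big]=\kappa G(s,t)\,\bE[\nabla u(X_t)].
\end{equation}
Choosing $t=s$ and the coordinate functions for $u$ shows that $w_s^2-d\kappa G(s,s)=\E[|\mu[X_s]|^2]$.

The choice $u=\phi(y-\cdot)$ gives
\begin{equation*}
\E\big[\D_{t,y}\,\mu[X_s]\big]=\beta\,\E\big[\Cov_\mu(X_s,\phi(y-X_t))\big]=-\beta\kappa G(s,t)\,(\nabla\phi*\bar\mu_t)(y).
\end{equation*}
This is the kernel of the projection of $\mu[X_s]$ onto the first chaos, so Bessel's inequality proves the lower bound. For the upper bound, integration by parts under $P^\kappa$ gives
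\begin{equation*}
\mu[X_s]=\beta\kappa\,\mu\Big[\sum_tG(s,t)\nabla\omega_t(X_t)\Big]=-\beta\kappa\,\mu\Big[\sum_tG(s,t)\eta_t(\nabla\phi)\Big].
\end{equation*}
By Lemma~\ref{lem:frame}~(ii) and (iii), the last sum is centered under $\bP$ and has second moment at most $\|\nabla\phi\|_2^2\sum_tG(s,t)^2$. Jensen's inequality completes the proof.
\end{proof}

\begin{lemma}\label{lem:var}
If $D\le4$, then $\Var F=o(|\Lambda|)$ as $L\to\infty$.
\end{lemma}

\begin{proof}
Put $\gamma_L=L^{4-D}$ for $D\le3$ and $\gamma_L=\log L$ for $D=4$. For small $\theta>0$, let $\Lambda_\theta$ consist of the sites at distance at least $\theta L$ from $\Z^D\setminus\Lambda$. The usual bounds on the Green function (see~\cite[Chapter 4]{LL}) give, for large $L$,
\begin{equation}\label{eq:green}
\sum_tG(s,t)^2\le C\gamma_L\quad(s\in\Lambda),\qquad\sum_tG(s,t)^2\ge c_\theta\gamma_L\quad(s\in\Lambda_\theta).
\end{equation}
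Fix a large $M$ and let $S=\{s\in\Lambda_\theta\colon w_s\le M\}$. For $t\in S$, the characteristic function of $\bar\mu_t$ is at least $1/2$ on the ball of radius $1/M$. By~\eqref{eq:phi} and Plancherel's identity, $\|\nabla\phi*\bar\mu_t\|_2\ge c_M>0$. Lemma~\ref{lem:width} then shows that
\begin{equation*}
\sum_{t\in S}G(s,t)^2\le C_M\qquad\text{for all }s\in S.
\end{equation*}
The matrix $\Gamma(s,t)=G(s,t)^2$ is positive semidefinite by Schur's product theorem. The Cauchy--Schwarz inequality and~\eqref{eq:green} therefore yield
\begin{equation*}
(c_\theta\gamma_L|S|)^2\le\langle\1_S,\Gamma\1_\Lambda\rangle^2\le\langle\1_S,\Gamma\1_S\rangle\langle\1_\Lambda,\Gamma\1_\Lambda\rangle\le C_M|S|\cdot C\gamma_L|\Lambda|.
\end{equation*}
As $\gamma_L\to\infty$, we conclude that $|S|=o(|\Lambda|)$.

If $w_s>M$, then some coordinate of $X_s$ has variance at least $M^2/d$ under $\bP$. By Lemma~\ref{lem:frame}~(i) and Theorem~\ref{thm:convex}~(i) and (iii), its density is at most $\sqrt d/M$. The function $z\mapsto\sup_{|y|\ge|z|}|\phi(y)|$ is integrable on $\R$, so $a_s\le C/M$. Now Theorem~\ref{thm:known}~(ii) gives
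\begin{equation*}
\limsup_{L\to\infty}\frac{\Var F}{|\Lambda|}\le C\theta+\frac C{\log M},
\end{equation*}
with $C$ independent of $\theta$ and $M$. It remains to let $M\to\infty$ and $\theta\downarrow0$.
\end{proof}

We return to the two systems, and write $m^i_s$ for the law of $X_s$ under $\mu_i$. For probability measures $m,m'$ on $\R^d$ and $f,g\in L^3(\R^d)$, define
\begin{equation}\label{eq:T}
T_{f,g}(m,m')=\int_{\R^d}\Big\{\big(m[f_x^2]-m[f_x]^2\big)m'[g_x]-\big(m[f_xg_x]-m[f_x]m[g_x]\big)m'[f_x]\Big\}\,\dd x.
\end{equation}
The next lemma is the central step.

\begin{lemma}\label{lem:jacobian}
Let $f=\phi*h$ and $g=\phi*k$ with $h,k\in C_c^\infty(\R^d)$. There is $K<\infty$, independent of $L$, such that
\begin{equation*}
\Big|\sum_{s\in\Lambda}\E\big[\beta_1T_{f,g}(m^1_s,m^2_s)-\beta_2T_{f,g}(m^2_s,m^1_s)\big]\Big|\le K\sqrt{|\Lambda|\Var F_2}.
\end{equation*}
\end{lemma}

\begin{proof}
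Fix $s\in\Lambda$ and $x\in\R^d$. Let $\partial$ and $\partial'$ be the derivatives with respect to $\xi_s$ in the directions $h_x$ and $k_x$. Since $\phi$ is even, $\partial\omega_s=f_x$ and $\partial'\omega_s=g_x$. Therefore
\begin{equation*}
\partial F_i=m^i_s[f_x],\quad\partial'F_i=m^i_s[g_x],\quad\partial\partial F_i=\beta_i\Var_{m^i_s}(f_x),\quad\partial\partial'F_i=\beta_i\Cov_{m^i_s}(f_x,g_x).
\end{equation*}
Consider the Jacobian $J_{s,x}=\partial F_1\,\partial'F_2-\partial'F_1\,\partial F_2$. The product rule gives
\begin{equation*}
\partial J_{s,x}=\big(\partial\partial F_1\,\partial'F_2-\partial\partial'F_1\,\partial F_2\big)-\big(\partial\partial F_2\,\partial'F_1-\partial\partial'F_2\,\partial F_1\big),
\end{equation*}
and hence
\begin{equation}\label{eq:first}
\int\partial J_{s,x}\,\dd x=\beta_1T_{f,g}(m^1_s,m^2_s)-\beta_2T_{f,g}(m^2_s,m^1_s).
\end{equation}

We now compute the expectation in a second way. With $\bar F_2=F_2-\E[F_2]$, we have
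\begin{equation*}
J_{s,x}=\partial'(\bar F_2\,\partial F_1)-\partial(\bar F_2\,\partial'F_1),
\end{equation*}
because the second derivatives of $F_1$ cancel. We apply $\partial$ and integrate by parts twice under $\P$:
\begin{equation*}
\E[\partial J_{s,x}]=\E\Big[\bar F_2\Big\{\big(\xi_s(h_x)\xi_s(k_x)-\langle h,k\rangle\big)m^1_s[f_x]-\big(\xi_s(h_x)^2-\|h\|_2^2\big)m^1_s[g_x]\Big\}\Big].
\end{equation*}
Let $\bP$, $X$ and $\eta$ refer to the first system. We integrate over $x$, substitute $x=X_s+z$, and sum over $s$. Since $\xi_s(h_{X_s+z})=\eta_s(h_z)$, the result is
\begin{equation}\label{eq:second}
\sum_s\int\E[\partial J_{s,x}]\,\dd x=\bE\Big[\bar F_2\sum_sQ(\eta_s)\Big],
\end{equation}
where
\begin{equation*}
Q(\eta_s)=\int\Big\{\big(\eta_s(h_z)\eta_s(k_z)-\langle h,k\rangle\big)f(-z)-\big(\eta_s(h_z)^2-\|h\|_2^2\big)g(-z)\Big\}\,\dd z.
\end{equation*}
Fubini's theorem applies because $f,g\in L^1$ and, by~\eqref{eq:conv}, the moments of $\eta_s(h_z)$ and $\eta_s(k_z)$ are bounded in $z$.

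The functional $Q$ lies in the second chaos and satisfies
\begin{equation*}
\|\D Q(\eta_s)\|\le C\int\big(|\eta_s(h_z)|+|\eta_s(k_z)|\big)\big(|f(-z)|+|g(-z)|\big)\,\dd z.
\end{equation*}
By Minkowski's inequality and Lemma~\ref{lem:frame}~(iii), $\bE\|\D Q(\eta_s)\|^2\le K^2$ for a constant $K$ independent of $s$ and $L$. The gradients for different $s$ are orthogonal, so Lemma~\ref{lem:frame}~(ii) gives
\begin{equation}\label{eq:additive}
\Var_{\bP}\Big(\sum_sQ(\eta_s)\Big)\le K^2|\Lambda|.
\end{equation}
Under $\bP$ the noise $\xi$ has law $\P$, so $\bar F_2$ is centered with variance $\Var F_2$. The claim follows from~\eqref{eq:first}, \eqref{eq:second}, \eqref{eq:additive} and the Cauchy--Schwarz inequality.
\end{proof}

To extract the overlap from $T_{f,g}$, we need to know that small balls have small Gibbs mass. Put $\delta_\eps(m)=\sup_xm(\{y\colon|y-x|\le2\eps\})$.

\begin{lemma}\label{lem:atoms}
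There is $C<\infty$ such that $\E[\delta_\eps(m^i_s)]\le C\eps^{d/2}$ for all $\eps>0$, $L$, $s$ and $i$.
\end{lemma}

\begin{proof}
We omit the index $i$. Let $\nu$ be the law of $X_s$ under the Gibbs measure from whose Hamiltonian the term $\omega_s(X_s)$ has been removed. Then $\nu$ is independent of $\omega_s$. Conditioning on $(X_t)_{t\ne s}$ shows that $\nu$ is a mixture of isotropic Gaussian laws with variance at least $\kappa/(2D)$. Its density is thus bounded by a deterministic constant. For a ball $B$ of radius $2\eps$, the Cauchy--Schwarz and Jensen inequalities give
\begin{equation*}
m_s(B)=\frac{\nu[\1_Be^{\beta\omega_s}]}{\nu[e^{\beta\omega_s}]}\le C\eps^{d/2}\,\nu[e^{2\beta\omega_s}]^{1/2}\,\nu[e^{-2\beta\omega_s}]^{1/2}.
\end{equation*}
The product of the last two factors does not depend on $B$ and has expectation at most $e^{2\beta^2}$.
\end{proof}

All the ingredients are now in place.

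\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix $r>0$ and $\eps>0$. Let $B$ be the closed ball of radius $\eps$ around the origin, and set
\begin{equation*}
f^*=|B|^{-1/2}\1_B,\qquad g^*=\1_{\{\eps<|\cdot|\le r+\eps\}},\qquad\chi=(f^*)^2*g^*.
\end{equation*}
The function $\chi$ is even and non-negative, and $\chi(y)=1$ if $2\eps<|y|\le r$. Hence
\begin{equation*}
R(m,m')=\iint\chi(y-y')\,m(\dd y)\,m'(\dd y')
\end{equation*}
is symmetric in $m$ and $m'$, and
\begin{equation}\label{eq:overlap}
\mu_1\otimes\mu_2\big(|X^1_s-X^2_s|\le r\big)\le R(m^1_s,m^2_s)+\delta_\eps(m^1_s).
\end{equation}

Expand~\eqref{eq:T} into four terms, with $(f,g)=(f^*,g^*)$. The first term equals $R(m,m')$, and the third vanishes since $f^*g^*=0$. The second and fourth have opposite signs. Each of them is at most $\delta_\eps(m)$ in absolute value, because
\begin{equation*}
0\le g^*\le1,\qquad m[f^*_x]\le|B|^{-1/2}\delta_\eps(m),\qquad\int m[f^*_x]\,\dd x=\int m'[f^*_x]\,\dd x=|B|^{1/2}.
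\end{equation*}
It follows that $|T_{f^*,g^*}(m,m')-R(m,m')|\le\delta_\eps(m)$.

Next we replace $f^*$ and $g^*$ by functions to which Lemma~\ref{lem:jacobian} applies. Up to sign, each of the four terms of $T_{f,g}(m,m')$ is an average of the integrals
\begin{equation*}
\int f(y_1-x)f(y_2-x)g(y_3-x)\,\dd x
\end{equation*}
over a probability measure on $(y_1,y_2,y_3)$ that depends only on $m$ and $m'$. By H\"older's inequality, $(f,g)\mapsto T_{f,g}(m,m')$ is continuous on $L^3\times L^3$, uniformly in $m$ and $m'$. Moreover, the space $\{\phi*h\colon h\in C_c^\infty\}$ is dense in $L^3$. Indeed, if $u\in L^{3/2}$ annihilates it, then $\widehat\phi\,\widehat u=0$, where $\widehat u\in L^3$ by the Hausdorff--Young inequality, and~\eqref{eq:phi} forces $u=0$. We can therefore choose $f=\phi*h$ and $g=\phi*k$, depending only on $\phi$, $r$ and $\eps$, such that
\begin{equation}\label{eq:approx}
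|T_{f,g}(m,m')-R(m,m')|\le\delta_\eps(m)+\eps^{d/2}\qquad\text{for all }m,m'.
\end{equation}

We insert~\eqref{eq:approx} into Lemma~\ref{lem:jacobian}. Using the symmetry of $R$ and Lemma~\ref{lem:atoms}, we obtain
\begin{equation*}
|\beta_1-\beta_2|\sum_s\E\big[R(m^1_s,m^2_s)\big]\le K\sqrt{|\Lambda|\Var F_2}+C\eps^{d/2}|\Lambda|.
\end{equation*}
Together with~\eqref{eq:overlap} and another application of Lemma~\ref{lem:atoms}, this gives
\begin{equation}\label{eq:final}
|\beta_1-\beta_2|\,q_L(r)\le K\sqrt{\frac{\Var F_2}{|\Lambda|}}+C\eps^{d/2}.
\end{equation}
Here $K$ depends on $r$ and $\eps$ but not on $L$, and $C$ depends on none of the three. If $D\le4$, the first term on the right tends to zero as $L\to\infty$ by Lemma~\ref{lem:var}. Letting $\eps\downarrow0$ afterwards proves (i).

For (ii), note that $G(s,t)\le C(1+|s-t|)^{2-D}$, which is square summable in $t$ when $D\ge5$. By Lemma~\ref{lem:width}, $\E\,\mu_i[|X_s|^2]$ is then bounded uniformly in $s$ and $L$ for $i=1,2$. Chebyshev's inequality gives the claim.
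\end{proof}

\begin{remark}
The argument leaves two questions open. First, the heuristics of~\cite{FH} say that chaos sets in when $|\beta_1-\beta_2|$ exceeds $(\Var F/|\Lambda|)^{1/2}$. This is the quantity that appears in~\eqref{eq:final}. However, to let $|\beta_1-\beta_2|\to0$ we would have to let $\eps\to0$ as well, and then $K$ is no longer bounded. We therefore do not obtain the predicted threshold. Second, we do not treat walks on $\Z^d$ such as the one in~\cite{FJ}. The invariance~\eqref{eq:shift} holds for them too, but the set of paths is not convex. We cannot apply Theorem~\ref{thm:convex}~(i) in that case, and we do not know how to prove~\eqref{eq:additive} without it.
\end{remark}

\section*{Appendix: Known results}

Both parts of Theorem~\ref{thm:known} follow from familiar arguments, for which we claim no originality.

\begin{proof}[Proof of Theorem~\ref{thm:known}]
(i) Gaussian integration by parts gives
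\begin{equation*}
\E\,\mu[H]=\beta\sum_s\E\,\mu^{\otimes2}\big[1-(\phi*\phi)(X^1_s-X^2_s)\big]\ge c_r\beta|\Lambda|(1-q_L(r)),
\end{equation*}
where $c_r=1-\sup_{|x|>r}(\phi*\phi)(x)$. This constant is positive, since $\phi*\phi$ is the characteristic function of an absolutely continuous law. As $\log Z^{\kappa,\beta}$ is convex in $\beta$ and has non-negative mean, we also have $\beta\,\E\,\mu[H]\le\E[\log Z^{\kappa,2\beta}]$. It thus suffices to bound the last expectation by $C|\Lambda|\beta\log\beta$.

For $z\in(\Z^d)^\Lambda$, let $p_z$ be the $P^\kappa$-probability that $X_s\in z_s+[0,1)^d$ for all $s$. Let $M_s(z_s)$ be the supremum of $\omega_s$ over this cube. Then $\E[e^{M_s(z_s)}]$ is a finite constant. Using the subadditivity of $u\mapsto u^{1/(2\beta)}$ and Jensen's inequality, we get
\begin{equation*}
\frac1{2\beta}\E[\log Z^{\kappa,2\beta}]\le\log\sum_zp_z^{1/(2\beta)}\,\E\big[e^{\sum_sM_s(z_s)}\big]\le C|\Lambda|+\log\sum_zp_z^{1/(2\beta)}.
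\end{equation*}
Extend configurations by zero outside $\Lambda$. We have $\langle x,G^{-1}x\rangle\ge\sum_{s\in\Lambda}|x_s-x_{s-e_1}|^2$ and $E^\kappa[e^{\langle X,G^{-1}X\rangle/(4\kappa)}]=2^{d|\Lambda|/2}$. For $\kappa\le1$, Markov's inequality therefore yields
\begin{equation*}
p_z\le C^{|\Lambda|}\exp\Big\{-\frac18\sum_{s\in\Lambda}|z_s-z_{s-e_1}|^2\Big\}.
\end{equation*}
These increments determine $z$, so $\sum_zp_z^{1/(2\beta)}\le(C\beta^{d/2})^{|\Lambda|}$, as required.

(ii) Put $u_{s,y}=\D_{s,y}F=\mu[\phi(y-X_s)]$, and let $\xi^{(\rho)}$ be a copy of $\xi$ with correlation $\rho$. The Gaussian covariance formula and hypercontractivity (see~\cite{Cha}) give
\begin{equation*}
\Var F=\int_0^1\sum_s\int\E\big[u_{s,y}(\xi)u_{s,y}(\xi^{(\rho)})\big]\,\dd y\,\dd\rho\le\int_0^1\sum_s\int\|u_{s,y}\|_{L^{1+\rho}(\P)}^2\,\dd y\,\dd\rho.
\end{equation*}
The variable $v_{s,y}=|u_{s,y}|/\|\phi\|_\infty$ takes values in $[0,1]$ and has mean at most $a_s$. Hence
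\begin{equation*}
\|v_{s,y}\|_{L^{1+\rho}(\P)}^2\le\E[v_{s,y}]^{2/(1+\rho)}\le\E[v_{s,y}]\,a_s^{(1-\rho)/2}.
\end{equation*}
Since $\int\E[v_{s,y}]\,\dd y\le\|\phi\|_1/\|\phi\|_\infty$, the proof is complete.
\end{proof}

\end{document}
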